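# Ideals of reduced crossed products beyond FC-hypercentral groups, and simplicity without unique trace

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the ideal intersection property of any action of a discrete group on a C\*-algebra is decided by a bundle of twisted group algebras built from the inner part of the action. For countable groups that are solvable, or linear in characteristic zero, we reduce it further to minimality of explicit commutative dynamical systems. In two large classes of groups we determine exactly when the criterion of Kennedy, Kroell and Sehnem is valid. In particular it is valid for hyperbolic groups, mapping class groups and $\mathrm{Out}(F_n)$. Finally, we construct a simple twisted group C\*-algebra of a metabelian group whose trace simplex is the Poulsen simplex. This answers a question of Bédos and Omland, and shows that simplicity of a crossed product does not force uniqueness of the equivariant pseudo-expectation.

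## 1. Introduction

Let $\alpha$ be an action of a discrete group $G$ on a C\*-algebra $A$. It has the *ideal intersection property* (IIP) if every nonzero ideal of $A\rtimes_rG$ has nonzero intersection with $A$. For minimal actions this means that $A\rtimes_rG$ is simple. Characterizing the IIP is the second of the two basic problems posed by Kennedy, Kroell and Sehnem [KKS].

### Known results

The problem has been solved in the following cases.

- $G$ is abelian (Olesen–Pedersen [OP]).
- $A$ is commutative (Kawabe [Kaw], building on [KK, BKKO, Ken]). Bray and Kennedy [BrK] recently characterized simplicity by stabilizers.
- A cohomological obstruction vanishes (Kennedy–Schafhauser [KS]).
- $G$ is FC-hypercentral ([KKS], extending Geffen–Ursu [GU]).

Minimal unital actions of C\*-simple groups always have the IIP [BKKO, BK].

Write $I(A)$ and $I_G(A)$ for the injective and $G$-injective envelopes, and $FC(L)$ for the subgroup of elements of a group $L$ with finite conjugacy class. The criterion of [KKS] is as follows.

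> **(K)** Let $q\neq0$ be a central projection of $I(A)$ whose distinct translates are orthogonal, and let $L$ be its stabilizer. Then no $r\in FC(L)\setminus\{e\}$ is implemented on $I(A)q$ by a unitary invariant under the centralizer $C_L(r)$.

For every group, (K) is equivalent to the *regular IIP*, in which one tests only ideals with $J=J^{\perp\perp}$ [KKS, Theorem 6.7].

An *equivariant pseudo-expectation* is an equivariant contractive completely positive (c.c.p.) map $A\rtimes_rG\to I_G(A)$ that fixes $A$. The IIP holds exactly when all such maps are faithful [KS, Theorem 6.6]. In the solved cases it holds exactly when there is only one such map. Whether simplicity always forces uniqueness has remained open; see [GU, AKN]. For twisted group algebras, Bédos and Omland asked whether simplicity implies uniqueness of the trace [BO2, §2.3 and Question 2.2]. Without a twist the answer is yes [BKKO].

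### New results

Put $Z=Z(I(A))=C(X)$, so that $X$ is the Stone space of the Boolean algebra of regular ideals of $A$. Let $p_g\in Z$ be the largest projection such that $\alpha_g$ is implemented on $I(A)p_g$ by a unitary $u_g\in I(A)p_g$. Define
$$v_g=u_g^*\lambda_g,\qquad \mathcal C=\overline{\operatorname{span}}\{zv_g:z\in Z,\ g\in G\}\subseteq I(A)\rtimes_rG .$$
Then $\mathcal C$ is the reduced C\*-algebra of a bundle of twisted groups $(H_x,\sigma_x)_{x\in X}$, where $H_x=\{g:p_g(x)=1\}$. The group $G$ acts on it by $\gamma_t=\operatorname{Ad}\lambda_t$. If $A$ is prime, then $X$ is a point and $\mathcal C=C_r^*(H,\sigma)$, where $H$ is the subgroup acting quasi-innerly and $\sigma$ is its Mackey cocycle.

Call an invariant C\*-algebra $D$ with $Z\subseteq D\subseteq\mathcal C$ *relatively minimal* if every nonzero invariant ideal of $D$ has nonzero intersection with $Z$. For commutative $D$, this says that no proper closed invariant subset of its spectrum maps onto $X$. If $X$ is a minimal $G$-space, it is ordinary minimality.

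**Theorem A.** *Let $A$, $G$ and $\alpha$ be arbitrary. The action has the IIP if and only if $\mathcal C$ is relatively minimal. Moreover, there is a canonical bijection between the ideals $J\subseteq A\rtimes_rG$ maximal subject to $J\cap A=0$ and the invariant ideals $K\subseteq\mathcal C$ maximal subject to $K\cap Z=0$.*

A *field* $N$ is a family of subgroups $N_x\le H_x$ such that $N_{tx}=tN_xt^{-1}$ and each set $\{x:g\in N_x\}$ is clopen. Let $p_g^N$ be the indicator of this set, and let $\mathcal C_N$ be the closed span of the spaces $Zp_g^Nv_g$.

For countable $G$ there are unique fields $R,S^{(0)},S^{(1)},\dots$ that agree, on a comeager set, with the amenable radical of $H_x$ and the derived series of its solvable radical (§4). Say that a group satisfies **(S)** if its amenable radical is virtually solvable and the quotient by that radical is C\*-simple or trivial.

**Theorem B.** *Let $G$ be countable, and suppose that $H_x$ satisfies (S) for a comeager set of $x$. The following are equivalent.*

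1. *The action has the IIP.*
2. *The centres of $\mathcal C_R,\mathcal C_{S^{(0)}},\mathcal C_{S^{(1)}},\dots$ are relatively minimal.*

*If $G$ is torsion-free, they are also equivalent to:*

3. *$\mathcal C_V$ is relatively minimal for every field $V$ such that $\mathcal C_V$ is commutative.*

*The hypothesis holds for every action if $G$ is virtually solvable, or linear in characteristic zero, or has only virtually polycyclic amenable subgroups.*

**Corollary.** *Let $G$ be a countable torsion-free group in one of these three classes, and let $A$ be simple. For an abelian normal subgroup $V$, let $Y_V$ be the set of unitary representations $U:V\to M(A)$ implementing $\alpha|_V$. This set is empty or a torsor under $\widehat V$, and $G$ acts on it affinely by $(tU)_g=\alpha_t(U_{t^{-1}gt})$. Then $A\rtimes_rG$ is simple if and only if $G$ acts minimally on every nonempty $Y_V$.*

The next theorem determines when the criterion of [KKS] suffices.

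**Theorem C.** *Let $G$ be a countable group whose amenable subgroups are virtually polycyclic, or a subgroup of a finitely generated subgroup of $GL_n(\mathbb C)$. The following are equivalent.*

1. *$G$ has no nontrivial amenable ICC subgroup.*
2. *For every action of $G$, the IIP is equivalent to (K).*
3. *For every action of $G$, the IIP, (K), and uniqueness of the equivariant pseudo-expectation are all equivalent.*

These conditions hold for hyperbolic groups, mapping class groups of finite-type surfaces and $\mathrm{Out}(F_n)$, whose amenable subgroups are finitely generated and virtually abelian. They also hold for some polycyclic groups that are not FC-hypercentral. They fail for $SL_3(\mathbb Z)$.

In general, simplicity does not force uniqueness.

**Theorem D.**

1. *There are a countable metabelian group $G$ of exponent $4$ and a cocycle $\sigma:G\times G\to\{\pm1\}$ such that $C_r^*(G,\sigma)$ is a simple AF algebra whose trace simplex is the Poulsen simplex.*
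2. *This group acts on $A=M_{2^\infty}$ so that $A\rtimes_rG$ is simple and has infinitely many equivariant conditional expectations onto $A$.*
3. *There is a 3-generated solvable group with a simple twisted group C\*-algebra that has more than one tracial state.*

By [AKN], part 2 also shows that generalized Powers averaging does not characterize simplicity of noncommutative crossed products.

Theorem A is a reduction. It does not give a group-theoretic test for simplicity of $C_r^*(H,\sigma)$ when $H$ is an arbitrary amenable group, and we do not claim one.

**Sources of ideas.** Theorem A is a C\*-analogue of the reduction to X-inner automorphisms in ring theory, due to Fisher, Montgomery, Passman and Lorenz [P2]. Related subalgebras occur for finite groups in [Rie, Ham2] and for groupoids in [BNRSW]. Theorem B is modelled on Zalesskii's intersection theorem for solvable group rings [P1, Chapter 9]. The use of Bessel's inequality on cosets comes from [BO1, GU, KKS], and the treatment of C\*-simple quotients follows [BK].

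## 2. The algebra $\mathcal C$

Put $B=I(A)$ and $\mathcal B=B\rtimes_rG$, with canonical faithful expectation $E:\mathcal B\to B$. We use three standard facts; see [Ham2], [KKS, §2] and, for the third, [Ham1, Proposition 5.1] and [GU, Proposition 3.8].

- **(I1)** $B$ and $Z$ are injective and monotone complete, and $X$ is extremally disconnected. If central projections $q_i$ have supremum $1$, then $\|b\|=\sup_i\|q_ib\|$.
- **(I2)** A c.c.p. map $B\to B$ that fixes $A$ is the identity. If $y\in B$ and $Ay=0$, then $y=0$.
- **(I3)** The projections $p_g$ exist, and $\{y\in B:yb=\alpha_g(b)y\text{ for all }b\in B\}=Zu_g$.

Take $u_e=1$. By (I3), $B'\cap B\lambda_g=Zv_g$. Hence $\mathcal C$ is a $\gamma$-invariant C\*-algebra commuting with $B$, and
$$v_g^*v_g=v_gv_g^*=p_g,\qquad u_gv_g=p_g\lambda_g,\qquad v_gc=\gamma_g(c)v_g\quad(c\in\mathcal C).\tag{2.1}$$

We have $v_gv_h=\sigma(g,h)v_{gh}$ with $\sigma(g,h)\in Z$ of modulus $p_gp_h\le p_{gh}$. Thus $H_x$ is a subgroup, and evaluation at $x$ gives a cocycle $\sigma_x$ on it. Inner automorphisms fix the centre, so $H_x$ fixes $x$.

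Let $\tau_x(c)=E(c)(x)$ for $c\in\mathcal C$. The GNS space of $\tau_x$ has orthonormal basis $(v_g)_{g\in H_x}$, so the GNS representation $\pi_x$ maps $\mathcal C$ onto $C_r^*(H_x,\sigma_x)$. Since $E$ is faithful, the $\pi_x$ with $x$ in any dense set separate points.

Restricting coefficients to a subgroup is contractive in a reduced twisted group algebra. Hence for every field $N$ there is a faithful equivariant conditional expectation
$$E_N:\mathcal C\to\mathcal C_N,\qquad zv_g\mapsto zp_g^Nv_g .$$

**Lemma 2.1.** *Let $Z\subseteq D\subseteq D'\subseteq\mathcal C$ be invariant C\*-algebras. If $D'$ is relatively minimal, so is $D$.*

*Proof.* Let $I$ be an invariant ideal of $D$ with $I\cap Z=0$. By (2.1), $v_gI=Iv_g$, so $K=\overline{\operatorname{span}}\,\mathcal CI$ is an invariant ideal of $\mathcal C$. If $z\in K\cap Z$ and $(e_i)$ is an approximate unit of $I$, then $z=\lim ze_i\in I$. Thus $K\cap Z=0$, and so $I\subseteq K\cap D'=0$. ∎

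**Remark.** For separable $A$, the algebra $\mathcal C$ can be computed from multipliers of ideals of $A$. Indeed, on an essential ideal of the regular ideal corresponding to $p_g$, one has $\alpha_g=\operatorname{Ad}u\circ\exp\delta$ for a unitary multiplier $u$ and a derivation $\delta$ ([OP, III, §6], [GU, §7]). By [Ped], $\delta$ is inner in the local multiplier algebra, so $u_g\in M_{\mathrm{loc}}(A)$. For simple $A$, even $u_g\in M(A)$ [SW, Theorem 3.6].

## 3. Proof of Theorem A

Let $\mathcal P$ be the cone of completely positive $B$-bimodule maps $\mathcal B\to B$, and let $\mathcal E\subseteq\mathcal P$ be the set of conditional expectations.

Let $\phi\in\mathcal P$ and $c\in\mathcal C$. Bimodularity and (I3) give $\phi(c)\in Z$ and $\phi(c\lambda_g)\in Zu_g$. Therefore
$$\phi(c\lambda_g)=\phi(cp_g\lambda_g)=u_g\phi(cv_g).\tag{3.1}$$
In particular, $\phi$ is determined by its restriction to $\mathcal C$.

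For an ideal $J$ of $\mathcal B$, put
$$\mathcal P_J=\{\phi\in\mathcal P:\phi(J)=0\},\qquad J^\flat=\{c\in\mathcal C:\phi(c)=0\text{ for all }\phi\in\mathcal P_J\}.$$
The cone $\mathcal P_J$ is stable under $\phi\mapsto\phi(c^*\cdot\,c)$ for $c\in\mathcal C$, and under $\phi\mapsto\alpha_t^{-1}\circ\phi\circ\operatorname{Ad}\lambda_t$. By polarization, $J^\flat$ is an invariant ideal of $\mathcal C$. Faithfulness of $E$ gives $0^\flat=0$.

**Lemma 3.1.** *Every conditional expectation $\psi:\mathcal C\to Z$ that vanishes on $J^\flat$ extends to an element of $\mathcal E$ that vanishes on $J$.*

*Proof.* Fix a finite set $F\subseteq G$ containing $e$. Let $\mathcal S$ be the finite-dimensional real span of the real and imaginary parts of the $v_g$, $g\in F$. Write $\phi_x(c)=\phi(c)(x)$, and similarly $\psi_x$. For $h\in\mathcal S$, consider the closed set
$$X_h=\{x:\psi_x(h)\ge1\text{ and }\phi_x(h)\le0\text{ for all }\phi\in\mathcal P_J\}.$$

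We claim that $X_h$ is nowhere dense. Otherwise it contains the support of a nonzero projection $q\in Z$, so $\phi(qh)\le0$ for all $\phi\in\mathcal P_J$. Put $c=(qh)_+$. Applying the inequality to $\phi(c\,\cdot\,c)$ gives $\phi(c^3)\le0$. Hence $c^3\in J^\flat$, and so $c\in J^\flat$. Then $q\le\psi(qh)\le\psi(c)=0$, which is absurd.

Fix a countable dense set $\mathcal S_0\subseteq\mathcal S$. By Baire's theorem, $X'=X\setminus\bigcup_{h\in\mathcal S_0}X_h$ is dense. For $x\in X'$, the functional $\psi_x|_{\mathcal S}$ lies in the closure of the convex cone $\{\phi_x|_{\mathcal S}:\phi\in\mathcal P_J\}$. If it did not, separation would give $h_0\in\mathcal S$ with $\psi_x(h_0)=3$ and all $\phi_x(h_0)\le0$. Choosing $h\in\mathcal S_0$ with $\|h-(h_0-1)\|\le1$ would then give $x\in X_h$.

Let $\varepsilon>0$. By continuity, each $x\in X'$ has a clopen neighbourhood, with indicator $q$, for which some $\phi\in\mathcal P_J$ satisfies
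$$\|q\phi(v_g)-q\psi(v_g)\|\le\varepsilon\qquad(g\in F).$$
In particular $\|q\phi\|=\|q\phi(1)\|\le1+\varepsilon$. For $b=\sum_{g\in F}b_g\lambda_g$, define
$$\Psi(b)=\sum_g b_gu_g\psi(v_g).$$
By (3.1), and since $\phi(J)=0$,
$$\|q\Psi(b)\|\le(1+\varepsilon)\|b+J\|+\varepsilon\sum_g\|b_g\|.$$
These projections $q$ have supremum $1$. Using (I1) and letting $\varepsilon\to0$, we get $\|\Psi(b)\|\le\|b+J\|$.

As $F$ was arbitrary, $\Psi$ extends to a norm-one projection $\mathcal B\to B$ that vanishes on $J$. It is a conditional expectation by Tomiyama's theorem, and it extends $\psi$. ∎

For a subset $Y\subseteq\mathcal B$, let $\mathcal E(Y)=\{\phi\in\mathcal E:\phi(Y)=0\}$. Below, $J$ denotes an ideal of $\mathcal B$, $J_0$ an ideal of $A\rtimes_rG$, and $K$ an invariant ideal of $\mathcal C$.

**Lemma 3.2.**

*(a) $\mathcal E(J_0)\ne\emptyset$ if and only if $J_0\cap A=0$. Likewise, $\mathcal E(K)\neq\emptyset$ if and only if $K\cap Z=0$.*

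*(b) The three families of sets $\{\mathcal E(J)\}$, $\{\mathcal E(J_0)\}$ and $\{\mathcal E(K)\}$ coincide.*

*Proof.* (a) Necessity is clear. If $J_0\cap A=0$, injectivity extends the inclusion $A\to B$ to a c.c.p. map $(A\rtimes_rG)/J_0\to B$. Compose it with the quotient map and extend to $\mathcal B$. By (I2), the result lies in $\mathcal E(J_0)$.

If $K\cap Z=0$, injectivity of $Z$ gives a conditional expectation $\mathcal C\to Z$ that vanishes on $K$. Extend it by Lemma 3.1 with $J=0$.

(b) Lemma 3.1 and (3.1) give $\mathcal E(J)=\mathcal E(J^\flat)$. Conversely, the ideal $J$ generated by $K$ is the closed span of the elements $bc\lambda_g$ with $b\in B$ and $c\in K$. By (3.1), $\mathcal E(J)=\mathcal E(K)$.

The ideal $J$ generated by $J_0$ is the closed span of $BJ_0B$, so $\mathcal E(J)=\mathcal E(J_0)$. Conversely, given $J$, put $J_0=J\cap(A\rtimes_rG)$ and let $\phi\in\mathcal E(J_0)$. The map induced by $\phi$ on $(A\rtimes_rG)/J_0$ extends to a c.c.p. map $\mathcal B/J\to B$. By (I2), this gives $\phi'\in\mathcal E(J)$ with $a\phi'(\lambda_g)=a\phi(\lambda_g)$ for all $a\in A$. Hence $\phi'=\phi$, and $\mathcal E(J_0)=\mathcal E(J)$. ∎

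*Proof of Theorem A.* Let $\mathfrak F$ be the collection of nonempty members of the common family. Since $E$ is faithful, an ideal of any of the three kinds is zero exactly when $E$ vanishes on it. So the IIP and relative minimality of $\mathcal C$ both say that every member of $\mathfrak F$ contains $E$.

For $\mathcal F\in\mathfrak F$, let $J_0(\mathcal F)$ be the largest ideal of $A\rtimes_rG$ on which all members of $\mathcal F$ vanish. Then $\mathcal E(J_0(\mathcal F))=\mathcal F$, and both operations reverse inclusions. It follows that $\mathcal F\mapsto J_0(\mathcal F)$ is a bijection from the minimal members of $\mathfrak F$ to the ideals maximal subject to $J_0\cap A=0$. The same argument applies to invariant ideals of $\mathcal C$. ∎

## 4. Proof of Theorem B

In this section $G$ is countable, and "generic" means "in a comeager set".

Every Borel subset of $X$ differs from a unique clopen set by a meager set. Apply this to the sets $\{x:g\in N_x\}$ for an equivariant Borel family of subgroups $N_x\le H_x$. The subgroup and equivariance conditions are closed, so the family agrees generically with a unique field.

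An element lies in the amenable (respectively solvable) radical when its normal closure is amenable (respectively solvable). These are Borel conditions on a subgroup of $G$, as is membership in the derived subgroup. This defines the fields $R$ and $S^{(j)}$.

**Lemma 4.1.** *Suppose that $H_x/R_x$ is C\*-simple or trivial for generic $x$. If $\mathcal C_R$ is relatively minimal, so is $\mathcal C$.*

*Proof.* Let $K$ be an invariant ideal of $\mathcal C$ with $K\cap Z=0$, and fix a generic $x$. The states of $\mathcal C$ that vanish on $K$ and restrict to $\mathrm{ev}_x$ on $Z$ form a nonempty compact convex $H_x$-invariant set.

Let $F\subseteq H_x\setminus R_x$ be finite and let $\varepsilon>0$. By Powers averaging for C\*-simple groups [Haa, Ken], there are $t_1,\dots,t_n\in H_x$ such that, for $g\in F$,
$$\Big\|\frac1n\sum_j\gamma_{t_j}(v_g)\Big\|\le\Big\|\frac1n\sum_j\lambda_{H_x/R_x}(t_jgt_j^{-1})\Big\|<\varepsilon .$$
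The first inequality is the usual domination, obtained by replacing a vector in a regular representation by its $\ell^2$-norms over cosets.

Averaging and taking a limit gives a state $\omega$ in our set with $\omega(v_g)=0$ for all $g\notin R_x$. Thus $\omega=\omega\circ E_R$, and $\omega$ vanishes on the invariant ideal $K'=\overline{E_R(K)}$ of $\mathcal C_R$. So every function in $K'\cap Z$ vanishes generically, and hence is zero. Therefore $K'=0$, and $K=0$ because $E_R$ is faithful. ∎

**Lemma 4.2.** *Let $N\le M$ be fields such that, generically, $M_x$ is amenable and $M_x/N_x$ has finite conjugacy classes. If $\mathcal C_M$ has a nonzero invariant ideal $K$ with $K\cap\mathcal C_N=0$, then its centre $D$ is not relatively minimal.*

*Proof.* Write $w_g=p_g^Mv_g$. Following Kleppner [Kle], call $g$ *regular at $x$* if $g\in FC(M_x)$ and $\sigma_x(t,g)=\sigma_x(g,t)$ for all $t\in C_{M_x}(g)$.

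For finite $P\subseteq G$, let $X_{g,P}$ be the closed set of $x$ at which $g$ is regular with $M_x$-conjugacy class contained in $P$. Choose an invariant comeager set $X_0$ on which the hypotheses hold and which avoids the boundaries of all the $X_{g,P}$.

*Step 1: traces.* For $x\in X_0$, let $\mathcal T_x$ be the set of tracial states of $\mathcal C_M$ that vanish on $K$ and agree with $\tau_x$ on $\mathcal C_N$. States with the last two properties exist because $K\cap\mathcal C_N=0$. By amenability one of them is $M_x$-invariant, and it is tracial by (2.1). So $\mathcal T_x\neq\emptyset$.

Put $\mathcal T=\bigcup_{x\in X_0}\mathcal T_x$. Then
$$I=\{d\in D:\omega(d^*d)=0\text{ for all }\omega\in\mathcal T\}$$
is an invariant ideal of $D$ with $I\cap Z=0$. We show that $I\ne0$.

*Step 2: if $\omega\in\mathcal T_x$, $f\in D$, and $g$ is not regular at $x$, then $\omega(fw_g)=0$.* We may assume $g\in M_x$. For $t\in M_x$ we have $w_tw_gw_t^*=\zeta w_{tgt^{-1}}$, where $\zeta\in Z$ and $|\zeta(x)|=1$. Hence
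$$\omega(fw_g)=\zeta(x)\,\omega(fw_{tgt^{-1}}).$$
If the class of $g$ is finite, some $t$ commuting with $g$ has $\zeta(x)\neq1$, and we are done.

If the class is infinite, infinitely many of its elements lie in one coset of $N_x$. The $w_h$ with $h$ in that coset are orthonormal in $L^2(\omega)$, since $\omega=\tau_x$ on $\mathcal C_N$. By Bessel's inequality the numbers $\omega(fw_h)$ are square-summable over the coset. Their modulus is constant on the class, so it is zero.

*Step 3: a central element.* Choose $c\in K_+$ and a nonzero projection $q\in Z$ with $qE(c)\ge3q$. Choose a finite sum $a=\sum_{g\in F}z_gw_g$, with $e\in F$, such that $\|a-c\|<1$. Identify $q$ with its support. After shrinking $q$, each $g\in F$ satisfies one of the following.

(i) $g$ is regular at no point of $q\cap X_0$.

(ii) $g$ is regular throughout $q$, and fixed elements $t_1,\dots,t_n$ represent $M_x/C_{M_x}(g)$ for every $x\in q$.

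Indeed, if (i) fails, then $q$ meets the interior of some $X_{g,P}$. Shrink $q$ into that interior, and then to a small neighbourhood of a point where the class of $g$ has maximal size.

In case (ii), put
$$d_g=\frac1n\sum_jq\,w_{t_j}w_gw_{t_j}^* .$$
By regularity, $\pi_x(d_g)$ is central in $\pi_x(\mathcal C_M)$ for every $x$, so $d_g\in D$. Let $d=\sum z_gd_g$, summed over the $g$ in case (ii). Then $E(d)=qE(a)$, so $\|d\|\ge2$.

For $\omega\in\mathcal T$ and $f\in D$, traciality and Step 2 give
$$\omega(fd)=\omega(fqa)=\omega(fq(a-c)).$$
Hence $|\omega(fd)|\le\omega(|f|)$. This means that $|d|\le1$ almost everywhere for the measure $\omega|_D$. So $(|d|-1)_+$ is a nonzero element of $I$. ∎

*Proof of Theorem B.* By Theorem A and Lemma 2.1, (1) implies (2) and (3).

Suppose (1) fails. By Theorem A and Lemma 4.1, $\mathcal C_R$ has a nonzero invariant ideal $K$ with $K\cap Z=0$. Let $q_j$ be the indicator of the interior of the closed invariant set $\{x:S_x^{(j)}=\{e\}\}$. These closed sets cover a comeager set, so $\sup_jq_j=1$.

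Replace $K$ by a nonzero $q_jK$. Then $K\cap\mathcal C_{S^{(j)}}=0$. So there are consecutive terms $M\ge N$ of the chain $R\ge S^{(0)}\ge\dots\ge S^{(j)}$ with $K\cap\mathcal C_M\neq0$ and $K\cap\mathcal C_N=0$. Generically $M_x/N_x$ is finite or abelian, and Lemma 4.2 shows that (2) fails.

Now let $G$ be torsion-free and let $M$ be a field. Let $V$ be the field generically generated by the regular elements of $M_x$. Torsion-free FC groups are abelian, so these elements commute. By regularity the corresponding $\pi_x(v_g)$ commute too, so $\mathcal C_V$ is commutative. A central element of $C_r^*(M_x,\sigma_x)$ is supported on regular elements [Kle]. Thus $Z(\mathcal C_M)\subseteq\mathcal C_V$, and (3) implies (2) by Lemma 2.1.

It remains to check (S) for the subgroups $H$ of the listed groups. The virtually solvable case is trivial. By [BKKO, Theorems 1.6 and 1.7], a group with trivial amenable radical is C\*-simple if it is linear or has only countably many amenable subgroups.

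If the amenable subgroups of $G$ are virtually polycyclic, they are finitely generated. Then the quotient of $H$ by its amenable radical $R$ has only countably many amenable subgroups.

If $H$ is linear in characteristic zero, then $R$ is virtually solvable by the Tits alternative, and so is its Zariski closure $\overline R$. Hence $H\cap\overline R=R$, and $H/R\subseteq\overline H/\overline R$ is linear. ∎

*Proof of the Corollary.* Here $X$ is a point, fields are normal subgroups of $G$ contained in $H$, and $u_g\in M(A)$ by [SW]. For abelian normal $V$, the set $Y_V$ is nonempty exactly when $V\le H$ and $\mathcal C_V$ is commutative. In that case $\chi\mapsto(\chi(v_g)u_g)_{g\in V}$ identifies the spectrum of $\mathcal C_V$ equivariantly with $Y_V$. Apply Theorem B(3). ∎

## 5. Proof of Theorem C

Let $G$ be as in Theorem C. Its amenable subgroups are virtually solvable. For $W\le G$, put $W^+=W\cdot Z(C_G(W))$.

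**Lemma 5.1.** *Suppose that $G$ has no nontrivial amenable ICC subgroup. As $W$ ranges over the FC subgroups of $G$, there are only countably many groups $P=W^+$. Each has a finite series $P=P_0\ge\dots\ge P_m=\{e\}$, normalized by $\Lambda=N_G(P)$, such that $\Lambda$ has finite orbits on every $P_i/P_{i+1}$.*

*Proof.* There is a finite $F\subseteq W$ with $C_G(W)=C_G(F)$: take a generating set in the polycyclic case and a linear spanning set in the linear case. So $Z(W)=C_W(F)$ has finite index in $W$. Hence $Z(C_G(F))$ is a central subgroup of finite index in $P$. This proves countability, and shows that $V=Z(P)$ has finite index in $P$.

We next find a $\Lambda$-invariant subgroup $V_1\le V$ such that $\Lambda$ has finite orbits on $V/V_1$, and such that $V_1$ embeds as a spanning subgroup of a finite-dimensional complex $\Lambda$-module $\mathbf V$.

- In the polycyclic case, take a characteristic torsion-free subgroup of finite index, and put $\mathbf V=V_1\otimes\mathbb C$.
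- In the linear case, let $\mathfrak n$ be the nilradical of the commutative matrix algebra $\operatorname{span}V$. Put $V_1=V\cap(1+\mathfrak n)$, embedded in $\mathfrak n$ by the logarithm. The algebra $(\operatorname{span}V)/\mathfrak n\cong\mathbb C^k$ has finite automorphism group, so the orbits on $V/V_1$ are finite.

A finitely generated subgroup of $GL_n(\mathbb C)$ has a finite-index subgroup in which the eigenvalues of each element generate a torsion-free group [Rag, Theorem 6.11]. Apply this to $GL_d(\mathbb Z)$ in the first case and to the ambient group in the second. We obtain a finite-index normal subgroup $\Lambda_1\le\Lambda$ with no eigenvalue on $\mathbf V$ that is a root of unity other than $1$.

Suppose that $t\in\Lambda_1$ is not unipotent on $\mathbf V$. Then $U=(t-1)^{\dim\mathbf V}V_1$ is an infinite group on which $t^k-1$ is injective for every $k\ne0$. So $\langle U,t\rangle=U\rtimes\mathbb Z$ is metabelian and ICC, contrary to assumption.

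Thus $\Lambda_1$ acts unipotently. By Kolchin's theorem the series $V_{j+1}=[\Lambda_1,V_j]$ reaches the trivial group, and $P\ge V\ge V_1\ge V_2\ge\cdots$ is the required series. ∎

We use the following consequence of [KKS, Proposition 4.8 and Theorem 6.7].

> **(M)** Suppose there are $r\neq e$, a nonzero central projection $p\in I_G(A)$, and a $C_G(r)$-invariant unitary of $I_G(A)p$ implementing $\alpha_r$ there. Suppose also that the finite partial sums of $\sum_{t\in G/C_G(r)}\alpha_t(p)$ are uniformly bounded. Then (K) fails for the action on $A$.

*Proof of Theorem C.* Clearly (3) implies (2).

To see that (2) implies (1), let $L\le G$ be nontrivial, amenable and ICC. Then
$$c_0(G/L)\rtimes_rG\cong\mathcal K(\ell^2(G/L))\otimes C_r^*(L)$$
is prime and not simple. This minimal action has the regular IIP but not the IIP.

Now assume (1). Uniqueness of the equivariant pseudo-expectation always implies the IIP, which implies (K). So it suffices to show that non-uniqueness makes (K) fail.

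Apply the notation of §2 to $I_G(A)$, so that now $B=I_G(A)$. By $G$-injectivity there is an equivariant conditional expectation $\ell^\infty(G,B)\to B$, and it maps $\ell^\infty(G)$ into $Z$. Evaluating at $x$ gives an $H_x$-invariant mean. So every $H_x$ is amenable, and hence virtually solvable.

Non-uniqueness gives an equivariant conditional expectation $\Phi:\mathcal B\to B$ different from $E$ [KKS, Remark 8.2]. Put
$$y_g=\Phi(\lambda_g)\in Zu_g,\qquad f_g=y_g^*y_g=y_gy_g^*\in Z,\qquad \Sigma_x=\{g\ne e:f_g(x)\neq0\}\subseteq H_x .$$
Then $f_{tgt^{-1}}(tx)=f_g(x)$, and $O=\{x:\Sigma_x\ne\emptyset\}$ is nonempty, open and invariant.

If a subgroup $N$ is disjoint from $\Sigma_x$, then
$$\sum_{h\in gN}f_h(x)\le1\qquad(g\in G).\tag{5.1}$$
To see this, take a finite $F\subseteq gN$ and put $b=\sum_{h\in F}\lambda_hy_h^*$. Modulo the ideal of $B$ generated by $\{z\in Z:z(x)=0\}$, we have $y_n\equiv0$ for $n\in N\setminus\{e\}$. Hence $\Phi(b)$ and $\Phi(b^*b)$ are both congruent to the scalar $\sum_{h\in F}f_h(x)$. The Schwarz inequality gives (5.1).

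For $x\in O$, consider the series consisting of $H_x$ followed by the derived series of its solvable radical. Let $M_x$ be the last term that meets $\Sigma_x$, and let $N_x$ be the next term. If $g\in\Sigma_x\cap M_x$, its $M_x$-class lies in finitely many cosets of $N_x$, and $h\mapsto f_h(x)$ is a positive constant on that class. By (5.1), the class is finite.

Therefore $P(x)=FC(M_x)^+$ meets $\Sigma_x$. The map $x\mapsto P(x)$ is Borel and equivariant. By Lemma 5.1 it takes countably many values, and we fix a series for each value.

By Baire's theorem there are $P$, $i$, $r\in P_i\setminus\{e\}$ and $\varepsilon>0$ for which
$$\Omega_0=\{x\in O:P(x)=P,\ \Sigma_x\cap P_{i+1}=\emptyset,\ f_r(x)>\varepsilon\}$$
is nonmeager. Put $\Omega=C_G(r)\Omega_0$. Let $k<\infty$ be the number of cosets of $P_{i+1}$ that meet the $N_G(P)$-class of $r$.

We claim that each point $x$ lies in $t\Omega$ for at most $k/\varepsilon$ cosets $tC_G(r)$. After translating, we may assume $x\in\Omega_0$. Each coset in question has a representative $t$ with $t^{-1}x\in\Omega_0$. Then $t\in N_G(P)$ and $f_{trt^{-1}}(x)>\varepsilon$. Distinct cosets give distinct conjugates of $r$, so (5.1) proves the claim.

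Let $p\ne0$ be the projection that agrees generically with $1_\Omega$. It is $C_G(r)$-invariant, $pf_r\ge\varepsilon p$, and the sums in (M) are bounded by $k/\varepsilon$. The unitary $py_rf_r^{-1/2}\in Bp$ is $C_G(r)$-invariant and implements $\alpha_r$. By (M), condition (K) fails. ∎

**Example.** Let $N=\mathbb Z\times\mathbb Z^2$ with product $(m,v)(n,w)=(m+n+\det(v,w),v+w)$. Let $G=N\rtimes\mathbb Z$, where $\mathbb Z$ acts through a hyperbolic matrix in $SL_2(\mathbb Z)$. The quotient $G/Z(G)$ is ICC, so $G$ is not FC-hypercentral.

An ICC subgroup $L$ meets $Z(G)$ trivially, so $L\cap N$ is cyclic. Being normal in $L$, it is trivial. Then $L$ is cyclic, and hence trivial. So $G$ satisfies the conditions of Theorem C.

**Remark.** The proof that the groups $H_x$ for $I_G(A)$ are amenable works for any $G$. For unital $A$, the IIP for $A$ is equivalent to the IIP for $I_G(A)$ [Br]. So Theorem B, applied to $I_G(A)$, gives a commutative criterion for every countable group whose amenable subgroups are virtually solvable.

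## 6. Proof of Theorem D

This section is independent of the preceding ones. The main step is to construct a minimal affine system that is not uniquely ergodic.

**Proposition 6.1.** *There are a countable elementary abelian $2$-group $\Gamma$ and a closed translation-invariant affine subspace $Y\subseteq\mathbb F_2^\Gamma$ such that $\Gamma$ acts freely and minimally on $Y$, and the invariant probability measures form the Poulsen simplex.*

*Proof.* Distances between probability measures are total variation distances, $\sup_S|\mu(S)-\nu(S)|$. An *orbit measure* is the uniform measure on an orbit of a finite group.

We construct finite elementary abelian $2$-groups $\Gamma_0\le\Gamma_1\le\cdots$ and nonempty translation-invariant affine subspaces $Y_n\subseteq\mathbb F_2^{\Gamma_n}$. Restriction will map $Y_{n+1}$ to $Y_n$, and the following will hold.

**(a)** Every $\Gamma_{n+1}$-orbit in $Y_{n+1}$ maps onto $Y_n$.

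**(b)** Every invariant probability measure on $Y_n$ is within $2^{-n-3}$ of the image of an orbit measure on $Y_{n+1}$.

*Construction.* Start with $\Gamma_0=0$ and $Y_0=\mathbb F_2$. Given $Y_n$, the finite $2$-group $\Gamma_n$ acts linearly on the $\mathbb F_2$-space $Y_n-Y_n$. Hence this space has a basis $e_1,\dots,e_d$ such that every $U_i=\operatorname{span}(e_1,\dots,e_i)$ is invariant. Put $U_0=0$.

Choose an elementary abelian $2$-group $\Delta$ with $(|Y_n|+d)/|\Delta|\le2^{-n-3}$, and put $\Gamma_{n+1}=\Gamma_n\times\Delta^{d+1}$. Regard functions on $\Gamma_{n+1}$ as maps $F:\Delta^{d+1}\to\mathbb F_2^{\Gamma_n}$. The translate of $F$ by $(t,s)$ then restricts on $\Gamma_n$ to $t\cdot F(s)$.

Let $Y_{n+1}$ consist of all maps
$$F(s_0,\dots,s_d)=F_0(s_0)+F_1(s_1)+\dots+F_d(s_d),$$
where $F_0:\Delta\to Y_n$ is arbitrary and, for $1\le i\le d$,
$$F_i:\Delta\to U_i,\qquad\sum_{s\in\Delta}F_i(s)\in e_i+U_{i-1}.\tag{6.1}$$
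These conditions are affine and are preserved by translations of $\Delta^{d+1}$. They are preserved by $\Gamma_n$, which acts trivially on $U_i/U_{i-1}\cong\mathbb F_2$. Every such $F$ takes values in $Y_n$.

*Proof of (a).* Since $|\Delta|$ is even, (6.1) shows that $F_i$ is nonconstant modulo $U_{i-1}$. So it takes both values in $U_i/U_{i-1}$. Given $y\in Y_n$, fix $s_0$. Then choose $s_d,s_{d-1},\dots,s_1$ in turn so that the coefficients of $e_d,e_{d-1},\dots,e_1$ in $F(s)-y$ vanish. Later choices do not affect the coefficients already fixed. Thus $F(s)=y$.

*Proof of (b).* Given an invariant measure $\mu$, choose $F_0$ whose distribution is within $|Y_n|/|\Delta|$ of $\mu$. Take $F_i=e_i1_{\{0\}}$ for $i\geq1$. Then $F(s)=F_0(s_0)$ outside a set of proportion at most $d/|\Delta|$. So the distribution of $F$ is within $2^{-n-3}$ of $\mu$. The same is true of its $\Gamma_n$-average, which is the image of the orbit measure of $F$.

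*The limit.* Put $\Gamma=\bigcup\Gamma_n$ and $Y=\varprojlim Y_n\subseteq\mathbb F_2^\Gamma$. The action is minimal by (a).

Let $\nu_n$ be any invariant probability measure on $Y_n$. Using (b), choose successively orbit measures $\nu_{j+1}$ on $Y_{j+1}$, for $j\ge n$, whose images are within $2^{-j-3}$ of $\nu_j$. On each fixed $Y_k$ the images of the $\nu_j$ form a Cauchy sequence. The limits define an invariant measure $\nu$ on $Y$ whose marginal on $Y_k$ is within $\delta_k=2^{-k-2}$ of $\nu_k$, for every $k\ge n$.

The measure $\nu$ is ergodic. Indeed, suppose $\nu=\frac12(\nu'+\nu'')$ with $\nu',\nu''$ invariant. For $k>n$, the marginal of $\nu'$ on $Y_k$ is invariant and gives mass at least $1-2\delta_k$ to the orbit supporting $\nu_k$. So it is within $2\delta_k$ of $\nu_k$, and within $3\delta_k$ of the marginal of $\nu$. Letting $k\to\infty$ gives $\nu'=\nu$.

Taking $\nu_n$ to be a marginal of a given invariant measure, with $n$ large, shows that the ergodic measures are dense. Taking $n=0$ and the two point masses on $\mathbb F_2$ gives invariant measures for which $\{y:y(0)=1\}$ has mass at most $1/4$ and at least $3/4$ respectively. The invariant measures therefore form a nontrivial metrizable Choquet simplex with dense extreme points. This is the Poulsen simplex [LOS].

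Finally, in a minimal action of an abelian group all points have the same stabilizer. Regarding the members of $Y$ as functions on the quotient of $\Gamma$ by this stabilizer makes the action free. ∎

**Lemma 6.2.** *Let a countable group $L$ act transitively on a set $T$, and let $Y\subseteq\mathbb F_2^T$ be a nonempty closed invariant affine subspace. Then*
$$C(Y)\rtimes_rL\cong C_r^*(V\rtimes L,\sigma),$$
*where $V$ is a cyclic $\mathbb F_2[L]$-module and $\sigma$ takes values in $\{\pm1\}$.*

*Proof.* Let $\widetilde V$ be the group of functions on $Y$ generated by $-1$ and the functions $y\mapsto(-1)^{y(t)}$, $t\in T$. Put $V=\widetilde V/\{\pm1\}$. The unitaries $\xi\lambda_l$, with $\xi\in\widetilde V$ and $l\in L$, form a central extension of $V\rtimes L$ by $\{\pm1\}$. By the Stone–Weierstrass theorem their span is dense.

The Haar measure $m$ of the affine space $Y$ is invariant and has full support. Nonconstant members of $\widetilde V$ have integral zero. So $m\circ E$ is a faithful trace, and a section of the extension is an orthonormal basis of its GNS space. The GNS representation is therefore the regular representation twisted by the cocycle of that section. ∎

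*Proof of Theorem D.* (1) Take $\Gamma$ and $Y$ from Proposition 6.1. By Lemma 6.2,
$$C(Y)\rtimes_r\Gamma\cong C_r^*(G,\sigma),\qquad G=V\rtimes\Gamma .$$
The group $G$ is metabelian and locally finite, and satisfies $g^4=e$. In particular the algebra is AF. It is simple because the action is free and minimal [AS].

For $t\neq0$, freeness gives a partition of $Y$ into clopen sets that are disjoint from their $t$-translates. So every trace vanishes on $C(Y)\lambda_t$. The trace simplex is therefore the simplex of invariant measures, which is the Poulsen simplex.

(2) Write $G$ as a strictly increasing union of finite $2$-groups $G_n$, and let $\rho_n$ be the $\sigma$-regular representation of $G_n$. The restriction of $\rho_{n+1}$ to $G_n$ is a multiple of $\rho_n$. So there are unital embeddings $B(\ell^2G_n)\to B(\ell^2G_{n+1})$ carrying $\rho_n(g)$ to $\rho_{n+1}(g)$.

The limit is $A=M_{2^\infty}$, and it contains unitaries with $u_gu_h=\sigma(g,h)u_{gh}$. Put $\alpha_g=\operatorname{Ad}u_g$. Since $\sigma^2=1$, the map $a\lambda_g\mapsto au_g\otimes\lambda_g^\sigma$ is an isomorphism
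$$A\rtimes_rG\cong A\otimes C_r^*(G,\sigma).$$
This algebra is simple. Each tracial state $\omega$ of $C_r^*(G,\sigma)$ gives a different equivariant conditional expectation $\mathrm{id}\otimes\omega$.

(3) We use a variant of the Hall–Neumann embedding trick. Choose $a\in\Gamma^{\mathbb Z}$ containing every finite word over $\Gamma$. Let $b$ be the shift, and put $L=\langle a,b\rangle\le\Gamma^{\mathbb Z}\rtimes\mathbb Z$. This metabelian group acts transitively on $\Gamma\times\mathbb Z$ and preserves $Y^{\mathbb Z}\subseteq\mathbb F_2^{\Gamma\times\mathbb Z}$.

The shifts of $a$ induce every element of $\Gamma^{[-n,n]}$ on $Y^{[-n,n]}$, so $L$ acts minimally on $Y^{\mathbb Z}$. A nontrivial element of $\Gamma^{\mathbb Z}$ has no fixed points. A fixed point of $\eta b^k$, with $\eta\in\Gamma^{\mathbb Z}$ and $k\ne0$, satisfies $y_j=\eta_jy_{j-k}$ for all $j$. Changing one distant coordinate violates this, so the action is topologically free. Hence $C(Y^{\mathbb Z})\rtimes_rL$ is simple [AS].

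By Lemma 6.2 this is a twisted group algebra of $V'\rtimes L$, where $V'$ is a cyclic module. That group is solvable and 3-generated. Distinct invariant measures $\nu$ on $Y$ give distinct $L$-invariant measures $\nu^{\otimes\mathbb Z}$, and hence distinct traces. ∎
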